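\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\bb}{\mathbb}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\one}{\mathbf 1}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Bd}{\mathrm{Bd}}
\newcommand{\wa}{w^{\mathrm a}}
\newcommand{\ga}{g^{\mathrm a}}

\begin{document}

\title[The open KPZ equation from speed-change exclusion]{Derivation of the open KPZ equation from speed-change exclusion processes with general reservoirs and initial data}
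\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weakly asymmetric speed-change exclusion processes of gradient type on $\{1,\dots,n-1\}$, in contact with reservoirs at a density where the flux is critical. Near the boundary the rates are arbitrary local perturbations, of order $1/\sqrt n$, of arbitrary reversible local rates, so that the invariant measure is in general unknown. We prove that the height function converges to the solution of the open KPZ equation as soon as its initial value converges uniformly to a continuous function. No entropy bound and no H\"older bound is required at time zero. The boundary parameters are given by a Green--Kubo formula and take all real values.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
The weak KPZ universality conjecture predicts that a one-dimensional interface with a weak, slope-dependent growth mechanism is described on large scales by the Kardar--Parisi--Zhang (KPZ) equation. For a particle system between two reservoirs, the expected limit is the \emph{open KPZ equation}
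\begin{equation}\label{eq:KPZ}
dh=D\Delta h\,dt+\lambda D(\nabla h)^2dt+\sqrt{2\chi D}\,d\mc W,\qquad \nabla h(0)=\alpha_-,\quad \nabla h(1)=\alpha_+ .
\end{equation}
Its gradient solves the stochastic Burgers equation with Dirichlet boundary conditions.

Two methods have led to this equation. The first is the theory of energy solutions \cite{GJ,GJS,GP}. It applies to gradient speed-change processes, whose diffusivity depends on the density, but it needs an explicit invariant measure and an initial law with bounded relative entropy. Gon\c calves, Perkowski and Simon \cite{GPS} extended it to the interval. They derived \eqref{eq:KPZ} with $\alpha_\pm=0$ from the weakly asymmetric simple exclusion process (WASEP) at density $\frac12$, with reservoirs that preserve the Bernoulli measure, started from that measure.

The second method is the microscopic Cole--Hopf transformation \cite{BG}. Corwin and Shen \cite{CS} and Parekh \cite{Par} used it for the WASEP under Liggett's condition on the boundary rates. Approximate transformations, introduced in \cite{DT}, allowed Yang to treat long jumps \cite{Y22} and, on the torus, configuration-dependent asymmetries \cite{Y23,Y24}. The work closest to ours is \cite{Y25}, where the bulk dynamics is the WASEP, the boundary rates are arbitrary perturbations of order $n^{-1/2}$ of constants, and the initial height satisfies H\"older moment bounds. In all these exclusion models the symmetric part of the dynamics is linear.

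A nonlinear diffusivity has been reached out of equilibrium for Ginzburg--Landau diffusions, on the line \cite{Ygl} and recently on the half-line \cite{Y26}. In \cite{Y26} the dynamics preserves a product measure, and the initial law has a density bounded by a small power of $n$ with respect to it. For symmetric gradient exclusion processes, Landim and Sethuraman \cite{LS} obtain Gaussian non-equilibrium fluctuations when the initial entropy is $o(n^{d/2})$.

\subsection{Purposes of this work}
Theorem \ref{theo:main} derives \eqref{eq:KPZ} in a setting which combines the following three features.
\begin{itemize}
\item The bulk dynamics is any non-degenerate gradient speed-change exclusion process of the type considered in \cite{GJ}, at any critical point $\rho$ of its flux.
\item Near the boundary, the leading rates are arbitrary reversible local functions, and the corrections of order $n^{-1/2}$ are arbitrary local functions.
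\item The initial height is only assumed to converge in $\mc C([0,1])$. Deterministic configurations, whose entropy is of order $n$, are allowed. This assumption is also necessary for the conclusion.
\end{itemize}
The theorem contains the convergence results of \cite{GPS} and the convergence theorem on the interval of \cite{Y25}. To our knowledge it is the first derivation of the KPZ equation from an exclusion process with nonlinear diffusivity started from a deterministic configuration. We do not remove the gradient conditions in the bulk, and we treat neither the half-line nor narrow wedge data.

The proof has three ingredients.

\subsubsection{A boundary corrector}
Relative to the Bernoulli measure, the boundary produces entropy at rate $n$. This is exactly too large for the Boltzmann--Gibbs principle. We reduce the rate to $n^{1-a}$ by tilting the measure near the boundary. The power gain comes from a hole-filling argument in which conditional expectations serve as cutoffs, as in \cite{GGM}. The corrector also determines $\alpha_\pm$.

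\subsubsection{Decay of the entropy}
While the height stays bounded, a two-scale logarithmic Sobolev inequality in the spirit of \cite{GOVW,Fa} gives a Nash-type inequality, and the initial entropy decays roughly like $1/t$. Smaller entropy improves the Boltzmann--Gibbs principle, which we prove by the multiscale replacement of \cite{GJ,GPS}, written with flows as in \cite{JM}. This in turn improves the regularity of the height, and hence the entropy bound.

\subsubsection{The initial layer}
This loop starts only at a time slightly larger than $n^{-1/2}$. Before that time we prove an approximate maximum principle, using exponentials of the height with a large parameter. A local entropy estimate of Fritz's type \cite{Fr} handles the boundary at the earliest times.

\subsection{Outline of the paper}
Section \ref{s2} defines the model and Section \ref{s3} states the result. Section \ref{s4} proves it from three propositions, which are established in Sections \ref{s5}, \ref{s6} and \ref{s7}. The computations involving the generator are in Appendix \ref{app}.

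\section{Model and definitions}\label{s2}

\subsection{The microscopic dynamics}
Fix $\rho\in(0,1)$ and $R\in\bb N$. Let $\ep=n^{-1/2}$ and $\Lambda_n=\{1,\dots,n-1\}$. For $\eta\in\{0,1\}^{\Lambda_n}$ we set $\eta(0)=\eta(n)=\rho$ and $\bar\eta=\eta-\rho$. The \emph{move} $x\in\{0,\dots,n-1\}$ turns $\eta$ into $\eta^x$. It exchanges $\eta(x)$ and $\eta(x+1)$ if $1\le x\le n-2$, flips $\eta(1)$ if $x=0$, and flips $\eta(n-1)$ if $x=n-1$. With $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$, the generator is
\[
\mc L_n=\sum_{x=0}^{n-1}r_x\nabla_x=\mc S+\ep\mc A,\qquad r_x=s_x+\ep b_x,
\]
where
\[
s_x=c_x\big[\eta(x)(1-\eta(x+1))+\eta(x+1)(1-\eta(x))\big].
\]
The function $c_x>0$ does not depend on $\eta(x),\eta(x+1)$, and $b_x$ is a real function which vanishes when $\eta^x=\eta$. Let $\nu_m$ be the Bernoulli product measure of density $m$, let $\wt W(m)=\int W\,d\nu_m$, and let $\tau_x$ be the shift. Each $s_x\nabla_x$ is reversible for $\nu_\rho$. We make three assumptions.

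\begin{itemize}
\item[(H1)] \emph{Locality.} For $R\le x\le n-1-R$ we have $c_x=\tau_xc$ and $b_x=\tau_xb$, where $c,b$ depend on the sites in $(-R,R]$. For the $R$ remaining moves at each end, $c_x$ and $b_x$ are arbitrary fixed functions of the $2R$ sites closest to that end.
\item[(H2)] \emph{Gradient conditions.} There are functions $g,\ga$ of the sites in $(-R,R)$, centered under $\nu_\rho$, such that
\[
c(\eta)(\eta(0)-\eta(1))=g-\tau_1g,\qquad b(\eta^{0,1})-b(\eta)=\tau_1\ga-\ga,
\]
where $\eta^{0,1}$ is $\eta$ with the sites $0$ and $1$ exchanged.
\item[(H3)] \emph{Critical density.} The flux $J(m)=\int(\eta(0)-\eta(1))\,b\,d\nu_m$ satisfies $J'(\rho)=0$.
\end{itemize}
The functions $b$ and $b_x$ may depend on $n$, provided that they converge and that the assumptions hold for every $n$. We omit this dependence from the notation.

The second identity in (H2) implies that the bulk dynamics on $\bb Z$ preserves every $\nu_m$. It follows from the first one when $b=Ec\,\eta(0)(1-\eta(1))$, which is the choice of \cite{GJ}. An example with nonlinear diffusivity is $c=1+\eta(-1)+\eta(2)$; for this $b$ one gets $\rho=(1+\sqrt7)/6$. Assumption (H3) plays the role of the condition $\rho=\frac12$ in \cite{GPS}. Without it the equation contains a transport term of order $\sqrt n$.

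The map $\eta(z)\mapsto1-\eta(n-z)$ sends this class of models to itself and exchanges the two ends. We call it the \emph{mirror symmetry}, and we use it to deduce statements on the right half from those on the left half.

\subsection{The macroscopic coefficients}
Put
\[
\chi=\rho(1-\rho),\qquad D=\wt c(\rho),\qquad \lambda=-\frac{J''(\rho)}{2D},\qquad v_n=nJ(\rho)-\frac{D\lambda^3\chi^2}{12}.
\]
Let $\iota_x=-1$ if the move $x$ carries a particle to the right, $\iota_x=1$ if it carries one to the left, and $\iota_x=0$ otherwise.

To define $\alpha_-$, consider $\mc S$ on the half-line $\{0,1\}^{\bb N}$, with Dirichlet form $\mc D(f)=\la-\mc Sf,f\ra$ in $L^2(\nu_\rho)$. For a centered local function $w$ let $\|w\|_{-1}^2=\sup_f\{2\la w,f\ra-\mc D(f)\}$, the supremum being over local $f$. It is finite by Lemma \ref{lem:poinc}, and $\la\cdot,\cdot\ra_{-1}$ denotes the associated scalar product. The two functions
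\begin{align*}
w&=\sum_{x<R}c_x\big(\eta(x)-\eta(x+1)\big)+\tau_Rg,\\
\wa&=\sum_{x<R}\Big(b_x(\eta^x)\frac{\nu_\rho(\eta^x)}{\nu_\rho(\eta)}-b_x(\eta)\Big)-\tau_R\ga
\end{align*}
are centered and depend on the first $2R$ sites. By (H2), $\mc A^*1$ is the sum of $\wa$ and of its counterpart at the right end, the adjoint being taken in $L^2(\nu_\rho)$. We set
\begin{equation}\label{eq:alpha}
\alpha_-=\frac1D\Big(\la w,\wa\ra_{-1}-\sum_{x<R}\Big[\int\iota_xb_x\,d\nu_\rho+J(\rho)\Big]\Big),
\end{equation}
and we let $\alpha_+$ be minus the value of $\alpha_-$ for the mirror model.

\subsection{Height function}
Let $H_t(x)$, $0\le x\le n-1$, satisfy $H_t(x)-H_t(x-1)=\bar\eta_t(x)$ and evolve as follows: the move $x$ adds $\iota_x$ to $H(x)$ and leaves the other heights unchanged. The value $H_0(0)\in\bb R$ is part of the initial condition. The rescaled height is
\[
h^n_t(x)=\ep H_{tn^2}(x)+v_nt .
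\]
We view it as an element of $\mc C([0,1])$ by linear interpolation between the points $x/(n-1)$.

\section{The limit equation and statement of the results}\label{s3}

Let $A_\pm=\alpha_\pm\pm\lambda\chi/2$. To a height $h$ we associate
\[
Z=e^{\lambda h},\qquad U=(Z-1)/\lambda,
\]
with $U=h$ if $\lambda=0$. Thus $Z=1+\lambda U$ in all cases.

\begin{definition}\label{def:KPZ}
A continuous adapted process $h$ solves \eqref{eq:KPZ} if, for every smooth $\varphi$ with $\nabla\varphi(0)=\nabla\varphi(1)=0$,
\begin{multline}\label{eq:weak}
U_t(\varphi)=U_0(\varphi)+D\int_0^t\big[U_s(\Delta\varphi)+A_+Z_s(1)\varphi(1)-A_-Z_s(0)\varphi(0)\big]ds\\
+\sqrt{2\chi D}\int_0^t\la Z_s\varphi,d\mc W_s\ra,
\end{multline}
where $\mc W$ is a cylindrical Wiener process on $L^2([0,1])$.
\end{definition}

For $\lambda=0$ this is the additive stochastic heat equation. For $\lambda\ne0$ it says that $Z$ solves the multiplicative stochastic heat equation with Robin conditions $\nabla Z(0)=\lambda A_-Z(0)$ and $\nabla Z(1)=\lambda A_+Z(1)$. We use the following known fact: for any real Robin parameters and any continuous positive initial condition, this equation has a unique continuous solution, which is a.s.\ strictly positive at all times. See \cite[Proposition 2.7]{CS} and \cite[Section 4]{Par}, and \cite[Appendix D]{GPS} for uniqueness in the form \eqref{eq:weak}. The shift $\pm\lambda\chi/2$ between $\alpha_\pm$ and $A_\pm$ is the one found in \cite{GPS}.

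\begin{theorem}\label{theo:main}
Assume \textup{(H1)--(H3)}, and assume that $h^n_0$ converges in law in $\mc C([0,1])$ to some $h_0$. Then, for every $T>0$, the process $h^n$ converges in law in the Skorokhod space $\mc D([0,T],\mc C([0,1]))$ to the solution $h$ of \eqref{eq:KPZ} started from $h_0$, with noise independent of $h_0$.
\end{theorem}

If $b$ and $b_x$ depend on $n$, the coefficients of the equation are the limits of those defined above.

The density fluctuation field $\mc Y^n_t=\ep\sum_x\bar\eta_{tn^2}(x)\delta_{x/n}$ is the derivative of the step function equal to $h^n_t(x)$ on $[\frac xn,\frac{x+1}n)$. This gives the following consequence.

\begin{corollary}
Under the same assumptions, $\mc Y^n$ converges in law to $\nabla h$ in $\mc D([0,T],\mc H^{-1})$, where $\mc H^{-1}$ is the dual of $H^1_0([0,1])$.
\end{corollary}

\begin{remark}
The model of \cite{GPS} has $\rho=\frac12$, $c_x=1$ and $b_x=En^{1/2-\gamma}\eta(x)(1-\eta(x+1))$ with $\gamma\ge\frac12$. Then $w=\wa=0$ and $\alpha_\pm=0$. For $\gamma=\frac12$ we find $\lambda=E$ and the Robin coefficients $\mp E^2/8$ of that paper. In \cite{Y25} the $c_x$ are all equal to one constant, so $w=0$ and the Green--Kubo term in \eqref{eq:alpha} is absent.
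\end{remark}

\begin{remark}
Every pair $(\alpha_-,\alpha_+)$ occurs, for any bulk dynamics. Indeed, raise the left reservoir density by $\ep\alpha$. This adds $-\alpha c_0\iota_0$ to $b_0$ and $\alpha c_0\bar\eta(1)/\chi$ to $\wa$. The function $-\mc S\sum_x(1-x/\ell)_+\eta(x)$ tends to $c_0\bar\eta(1)$ in $\|\cdot\|_{-1}$ as $\ell\to\infty$. Hence $\la w,c_0\bar\eta(1)\ra_{-1}=\chi\wt w'(\rho)=\chi(D-\wt c_0(\rho))$, by \eqref{eq:gprime}, and $\alpha_-$ increases by $\alpha$.
\end{remark}

\section{Proof of Theorem \ref{theo:main}}\label{s4}

By Skorokhod's representation theorem and conditioning, we may assume that $h_0^n$ is deterministic and converges uniformly to $h_0$. Fix $B>\|h_0\|_\infty+1$. Constants may depend on the model, $T$ and $B$. We write $\lesssim$ for an inequality up to a constant, and $\preceq$ for an inequality up to a power of $\log n$. An event is \emph{overwhelming} if its complement has probability $O(n^{-p})$ for every $p$. A \emph{dyadic} integer is a power of $2$, and $\eta^\ell=\ell^{-1}\sum_{z=1}^\ell\bar\eta(z)$.

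We regard $H$ as a Markov chain on the height functions with $H(0)\in H_0(0)+\bb Z$. At macroscopic time $t$ we identify $H$ with $h=\ep H+v_nt$. The operator $\mc S$ is reversible for the infinite measure $\nu(H)=\nu_\rho(\eta)$. Unless indicated otherwise, $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\nu)$, and
\[
\mf D(f)=n^2\sum_{z=0}^{n-1}\|\nabla_zf\|^2 .
\]
Let $\ell_0=\lceil n^{1/100}\rceil$. In Section \ref{s5} we construct a function $\psi$ of the $\ell_0$ sites closest to each end, with $\|\psi\|_\infty\lesssim\ell_0^3$, and an exponent $a\in(0,\frac1{2000})$. We put
\[
\mu=(1+\ep\psi)\nu,\qquad K=n^{1-a},\qquad q=n^{-a/2},\qquad \kappa=a/100,\qquad t_1=K^{-1/2}.
\]
At the microscopic level, $A_\pm$ is defined with $\la w,\psi\ra_{L^2(\nu_\rho)}$ in place of $\la w,\wa\ra_{-1}$. By Lemma \ref{lem:corr} this does not change its limit.

\subsection{The good set and the martingale decomposition}
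For $t\ge t_1$ let $\bar t$ be the largest number $2^jt_1\le t$, $j\in\bb N_0$, and define
\[
y_t=n^\kappa\big(1/\bar t+K^{1/3}\big),\qquad \delta_t=y_t/\sqrt K,\qquad L_t=n\sqrt{y_t/K}.
\]
These are the entropy at time $t$, the oscillation of the height, and the scale on which this oscillation is measured. Let $\mc G_t$ be the set of heights which satisfy (G1) and, if $t\ge t_1$, also (G2) and (G3):
\begin{itemize}
\item[(G1)] $\|h\|_\infty<B$;
\item[(G2)] $|h(x)-h(x')|<\delta_t$ whenever $|x-x'|\le L_t$;
\item[(G3)] for every dyadic $\ell<n$, $\ \sum_x(\tau_x\eta^\ell)^2\one\{\ell(\tau_x\eta^\ell)^2>\log^2n\}<y_t\log^3n$, the sum being over the blocks contained in $\Lambda_n$.
\end{itemize}
Let $\mf t$ be the minimum of $T+1$ and of the first time at which $h_t^n\notin\mc G_t$.

Write $Z_x=e^{\lambda h^n(x)}$, and similarly $U_x$. Let $e(s)=(e^{\lambda\ep s}-1)/(\lambda\ep)$, with $e(s)=s$ if $\lambda=0$. Dynkin's formula gives
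\begin{gather*}
dU_x=Dn^2\Delta U_x\,dt+n^{3/2}Z_xF_x\,dt+dM(x),\\
F_x=r_xe(\iota_x)+\ep^3v_n-D\big[e(\bar\eta(x+1))+e(-\bar\eta(x))\big],
\end{gather*}
where $\Delta$ is the Neumann Laplacian on $\{0,\dots,n-1\}$. The martingales $M(x)$ are orthogonal, since each move changes one height. Up to time $\mf t$ their jumps are $O(\ep)$, and
\begin{equation}\label{eq:QV}
d\la M(x)\ra_t=nZ_x^2\big(s_x+O(\ep)\big)dt .
\end{equation}
For a function $\varphi$ on $\{0,\dots,n-1\}$ let $\|\varphi\|_p^p=\frac1n\sum_x|\varphi_x|^p$, $\nabla_n\varphi_x=n(\varphi_x-\varphi_{x-1})$, and
\[
\beta(\varphi)=D\big(A_+\varphi_{n-1}Z_{n-1}-A_-\varphi_0Z_0\big),\qquad V(\varphi)=\sqrt n\sum_x\varphi_xZ_xF_x-\beta(\varphi).
\]
Let $P_\sigma=e^{\sigma Dn^2\Delta}$ and $\varphi^{\sigma,x}_z=nP_\sigma(x,z)$. For $s\le t\le\mf t$,
\begin{equation}\label{eq:mild}
U_t=P_{t-s}U_s+\Bd_{s,t}+I_{s,t}+\Err_{s,t},
\end{equation}
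where
\begin{gather*}
\Bd_{s,t}(x)=\int_s^{t\wedge\mf t}\beta_r(\varphi^{t-r,x})\,dr,\qquad I_{s,t}=\int_s^{t\wedge\mf t}P_{t-r}\,dM_r,\\
\Err_{s,t}(x)=\int_s^{t\wedge\mf t}V_r(\varphi^{t-r,x})\,dr .
\end{gather*}
The method of images gives the standard bounds
\begin{equation}\label{eq:kernel}
\|\varphi\|_1\lesssim1,\qquad\|\varphi\|_\infty+\|\nabla_n\varphi\|_1\lesssim\sigma^{-1/2},\qquad\|\nabla_n\varphi\|_\infty\lesssim\sigma^{-1}
\end{equation}
for $\varphi=\varphi^{\sigma,x}$ and $\sigma\le T+1$. For $\varphi^{\sigma,x}-\varphi^{\sigma,x'}$ they hold with the additional factor $1\wedge|x-x'|/(n\sqrt\sigma)$. Moreover $\int_0^{T+1}\|\varphi^{\sigma+t,x}-\varphi^{\sigma,x}\|_2^2\,d\sigma\lesssim\sqrt t$. By \eqref{eq:QV} and the Burkholder--Rosenthal inequality, for every $p$,
\begin{equation}\label{eq:I}
\|I_{s,t}(x)-I_{s,t'}(x')\|_{L^p(\bb P)}\lesssim_p|t-t'|^{1/4}+|(x-x')/n|^{1/2}+\ep .
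\end{equation}

With overwhelming probability there are at most $\log^2n$ moves in every time interval of length $n^{-10}$. On such an interval $h^n$ and the terms of \eqref{eq:mild} then vary by $O(\ep\log^2n)$. Estimates which hold with overwhelming probability at fixed times therefore hold at all times simultaneously, with this error. We use this without further mention.

\subsection{Three estimates}

\begin{proposition}[Initial layer]\label{prop:layer}
$\sup_{t\le t_1}\|h^n_t-h_0\|_\infty\to0$ in probability.
\end{proposition}

We say that a function $V$ has \emph{size} $(\mf b,\mf r)$ at time $r$ if
\[
|\la Vf,f\ra_\mu|\le\mf b\,\|f\|\,\mf D(f)^{1/2}+\mf r\,\|f\|^2\qquad\text{for all $f$ supported in }\mc G_r .
\]

\begin{proposition}[Deviation estimate]\label{prop:dev}
With overwhelming probability, \textup{(G3)} is not violated at time $\mf t$. Moreover, let $t_1\le s<t\le T+1$, and let $V_r$ be bounded on $\mc G_r$ by a power of $n$ and have size $(\mf b,\mf r)$ at every time $r\in[s,t]$. Then, with overwhelming probability, either $\mf t\le t$ or
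\[
\Big|\int_s^tV_r\,dr\Big|\preceq\mf b\sqrt{(t-s)\big(y_s+K(t-s)\big)}+\mf r\,(t-s).
\]
\end{proposition}

\begin{proposition}[Boltzmann--Gibbs principle]\label{prop:BG}
Let $r\ge t_1$, $y=y_r$, $\delta=\delta_r$, and let $\varphi$ satisfy \eqref{eq:kernel}. Then $|V_r(\varphi)|\lesssim n+\sqrt{n/\sigma}$ on $\mc G_r$, and $V_r(\varphi)$ has size $(\mf b,\mf r)$ with
\[
\mf b^2\preceq\frac{1+\delta^2y+\delta^2\sigma^{-1/2}}{n\sigma},\qquad\mf r\lesssim\ep\big(y^{3/2}+y\sigma^{-1/2}+\ell_0^4\sigma^{-1}\big).
\]
For bounded $\varphi$, the function $\frac1n\sum_x\varphi_xZ_x^2(s_x-2\chi D)$ has size $(\mf b,\mf r)$ with $\mf b\lesssim\ep$ and $\mf r\lesssim n^{-1/5}$.
\end{proposition}

\subsection{The process stays in the good set}

\begin{lemma}\label{lem:err}
With overwhelming probability, for all $t_1\vee\frac t2\le s\le t<\mf t$ and $|x-x'|\le L_t$,
\[
|\Err_{s,t}(x)|\preceq q^{1/4}n^\kappa,\qquad|\Err_{s,t}(x)-\Err_{s,t}(x')|\preceq q^{1/4}\delta_t .
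\]
\end{lemma}

\begin{proof}
On $[s,t]$ the parameters are comparable to their values $y,\delta,L$ at time $t$. We have
\[
\ep y=q\delta,\qquad\delta\lesssim n^\kappa,\qquad ty^3\lesssim n^{3\kappa}K,\qquad\ell_0^4\le y .
\]
Let $\sigma_0=y^2/(qn^2)$. By the first bound in Proposition \ref{prop:BG}, the times with $t-r\le\sigma_0$ contribute $O(n\sigma_0+\sqrt{n\sigma_0})=O(q\delta^2+\sqrt q\,\delta)=O(\sqrt q\,\delta)$.

Split the remaining times into $O(\log n)$ intervals on which $t-r\in[\sigma,2\sigma]$, with $\sigma_0\le\sigma\le t$. By Propositions \ref{prop:dev} and \ref{prop:BG}, one interval contributes at most
\begin{equation}\label{eq:window}
\zeta\Big(\frac{y+K\sigma}n\big(1+\delta^2y+\delta^2\sigma^{-1/2}\big)\Big)^{1/2}+\zeta\ep\big(\sigma y^{3/2}+y\big),
\end{equation}
up to logarithms. Here $\zeta=1$ for the first assertion, and $\zeta=1\wedge(y/K\sigma)^{1/2}$ for the second. Since $\sigma\ge\sigma_0$,
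\begin{equation}\label{eq:star}
\frac yn\big(1+\delta^2y+\delta^2\sigma^{-1/2}\big)\le q^2\delta^2+q^2\delta^4+\sqrt q\,\delta^2\lesssim\sqrt q\,\delta^2 .
\end{equation}
In the second case $\zeta^2K\sigma\le y$ and $\zeta\sigma y^{3/2}\lesssim\delta y$, so \eqref{eq:window} is $O(q^{1/4}\delta)$. In the first case we also need
\[
\frac{K\sigma}n\big(1+\delta^2y+\delta^2\sigma^{-1/2}\big)=q^2\Big(\sigma+\frac{\sigma y^3}K+\delta^2\sqrt\sigma\Big)\lesssim q^2n^{3\kappa}
\]
and $\ep\sigma y^{3/2}\lesssim\ep(ty^3)^{1/2}\lesssim qn^{2\kappa}$. Together with \eqref{eq:star}, these show that \eqref{eq:window} is $O(q^{1/4}n^\kappa)$.
\end{proof}

\begin{lemma}\label{lem:exit}
With overwhelming probability, $\mf t=T+1$ or $\|h^n_{\mf t}\|_\infty\ge B$. Moreover, $\sup_{t\le\mf t}\|\Err_{0,t}\|_\infty\to0$ in probability.
\end{lemma}

\begin{proof}
In view of Proposition \ref{prop:dev}, the first claim amounts to showing that (G2) does not fail at time $\mf t$. For $t\le2t_1$ it cannot fail, because $\delta_t\ge n^\kappa/2$.

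For $2t_1\le t<\mf t$ use \eqref{eq:mild} with $s=t/2$, and take $|x-x'|\le L_t$. Dropping the index $t$, we have $L/n=\delta/\sqrt y$. The increments between $x$ and $x'$ of the first three terms are, with overwhelming probability, at most a constant times
\[
\frac L{n\sqrt t}\lesssim n^{-\kappa/2}\delta,\qquad\frac Ln\log n,\qquad n^{\kappa/4}\sqrt{\frac Ln}=n^{\kappa/4}\Big(\frac K{y^3}\Big)^{1/4}\delta\le n^{-\kappa/2}\delta ,
\]
respectively. With Lemma \ref{lem:err}, the increment of $U$ is $o(\delta_t)$. The same is true of $h^n$, since $Z$ is bounded below. At time $\mf t$ the height jumps by at most $\ep=o(\delta_{\mf t})$, the threshold $\delta_t$ drops at most by a factor $2$, and $L_t$ does not increase. So (G2) still holds.

For the second claim, note that $\Err_{s,t}=P_{t-s'}\Err_{s,s'}+\Err_{s',t}$ and that $P$ is a contraction. Lemma \ref{lem:err} gives $\|\Err_{t_1,t}\|_\infty\preceq q^{1/4}n^\kappa\to0$. For $t\le t_1$, the term $\Err_{0,t}$ is uniformly small by \eqref{eq:mild}, Proposition \ref{prop:layer}, \eqref{eq:I} and the continuity of $h_0$.
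\end{proof}

\subsection{Tightness and characterization of limit points}
Define $\hat U^n_t=P_tU_0+\Bd_{0,t}+I_{0,t}$ for all $t\le T+1$. By \eqref{eq:kernel}, \eqref{eq:I} and Kolmogorov's criterion, $\hat U^n$ is tight and its limit points are continuous. By Lemma \ref{lem:exit} it is uniformly close to $U$ up to time $\mf t$.

Let $M^n_t(\varphi)=\frac1n\sum_x\varphi(\frac xn)M_{t\wedge\mf t}(x)$. By \eqref{eq:QV}, Proposition \ref{prop:dev} and the last part of Proposition \ref{prop:BG},
\[
\la M^n(\varphi)\ra_t-2\chi D\int_0^{t\wedge\mf t}\frac1n\sum_x\varphi(\tfrac xn)^2Z_x^2\,ds\longrightarrow0
\]
in probability. These brackets are bounded and the jumps vanish, so $M^n(\varphi)$ has bounded moments of all orders.

Let $(\hat U,M,\mf t_\infty)$ be a limit point of $(\hat U^n,M^n,\mf t)$, and let $\hat Z=1+\lambda\hat U$. In the right-continuous filtration generated by $(\hat U_t,M_t,t\wedge\mf t_\infty)$, each $M(\varphi)$ is a continuous martingale with bracket $2\chi D\int_0^{t\wedge\mf t_\infty}\int\varphi^2\hat Z^2$. By the martingale representation theorem there is a cylindrical Wiener process $\mc W$, on an extension of the probability space, such that $\hat U$ satisfies \eqref{eq:weak} up to time $\mf t_\infty$.

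Let $h$ be the global solution driven by $\mc W$, and let $U^*$ be its transform. Write both equations in mild form with the Neumann kernel. Then $m_t=\sup_u\bb E[(\hat U_t(u)-U^*_t(u))^2\one_{t<\mf t_\infty}]$ satisfies $m_t\lesssim\int_0^t(t-s)^{-1/2}m_s\,ds$. Hence $\hat U=U^*$ up to time $\mf t_\infty$. By Lemma \ref{lem:exit}, $\|h_{\mf t_\infty}\|_\infty\ge B$ on $\{\mf t_\infty\le T\}$. Therefore
\[
\limsup_n\bb P(\mf t\le T)\le\bb P\Big(\sup_{t\le T}\|h_t\|_\infty\ge B\Big).
\]
The right-hand side vanishes as $B\to\infty$, because $Z$ is continuous and strictly positive. This proves Theorem \ref{theo:main}.\qed

\section{The reference measure and the decay of the entropy}\label{s5}

\subsection{The boundary corrector}
Let $\mc V_\ell$ be the space of functions of the first $\ell$ sites, and let $E_\ell$ be the conditional expectation on $\mc V_\ell$ under $\nu_\rho$.

\begin{lemma}\label{lem:poinc}
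For $f\in\mc V_\ell$, $\mathrm{Var}_{\nu_\rho}(f)\lesssim\ell^2\sum_{z<\ell}\|\nabla_zf\|^2$. Consequently, let $\Psi$ be a centered function of the $\ell<n/4$ sites closest to each end, and let $\omega$ be a function of the heights which is unchanged by the $\ell$ moves closest to each end. Then
\begin{equation}\label{eq:poinc}
|\la\omega\Psi f,f\ra|\lesssim\frac\ell n\|\Psi\|_\infty\|\omega f\|\,\mf D(f)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
To flip the site $x\le\ell$, carry it to site $1$ by exchanges, flip it, and carry it back. The resulting increment of $f$ has squared norm $\lesssim\ell\sum_{z<\ell}\|\nabla_zf\|^2$. The Efron--Stein inequality gives the first claim.

For the second, condition on the heights $H(x)$, $\ell\le x\le n-1-\ell$. The end sites are then Bernoulli and $\omega$ is fixed. It remains to use $|\mathrm{Cov}(\Psi,f^2)|\lesssim\|\Psi\|_\infty E[f^2]^{1/2}\mathrm{Var}(f)^{1/2}$.
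\end{proof}

\begin{lemma}\label{lem:corr}
For $\ell\ge2R$, let $\psi_\ell\in\mc V_\ell$ be the centered solution of $-E_\ell\mc S\psi_\ell=\wa$. Then $\|\psi_\ell\|_\infty\lesssim\ell^3$ and $\la w,\psi_\ell\ra\to\la w,\wa\ra_{-1}$. Moreover, there are $a_0>0$ and $\phi\in\mc V_{3\ell}$ such that
\[
\wa+\mc S\psi_\ell=\sum_{z<3\ell}\nabla_z^*\nabla_z\phi,\qquad\|\phi\|_\infty\lesssim\ell^7,\qquad\sum_{z<3\ell}\|\nabla_z\phi\|^2\lesssim\ell^{-a_0}.
\]
\end{lemma}

\begin{proof}
On $\mc V_\ell$, the operator $E_\ell\mc S$ is a reversible Markov generator with spectral gap $\gtrsim\ell^{-2}$, and every configuration has mass at least $e^{-C\ell}$. On centered functions its semigroup therefore has $L^\infty$ norm at most $1\wedge e^{C\ell-ct/\ell^2}$, and its inverse has $L^\infty$ norm $O(\ell^3)$. This bounds $\psi_\ell$. The same argument bounds the centered solution $\phi$ of the displayed equation, because $\Psi=\wa+\mc S\psi_\ell$ lies in $\mc V_{2\ell}$ and is $O(\ell^4)$.

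The energy $e_\ell=\mc D(\psi_\ell)=\sup_{f\in\mc V_\ell}\{2\la\wa,f\ra-\mc D(f)\}$ increases to $e_\infty=\|\wa\|_{-1}^2$. Polarization gives the convergence of $\la w,\psi_\ell\ra$.

Consider the cutoff $\Pi=\ell^{-1}\sum_{s=2\ell}^{3\ell-1}E_s$. The function $\nabla_zE_sf$ equals $E_s\nabla_zf$ for $z<s$ and vanishes for $z>s$. For $z=s$ its norm is at most $2\|E_sf-E_{s-1}f\|$. These martingale increments are orthogonal, so Lemma \ref{lem:poinc} gives
\begin{equation}\label{eq:cut}
\mc D(\Pi f)\lesssim\sum_{z<3\ell}\|\nabla_zf\|^2+\ell^{-2}\mathrm{Var}(E_{3\ell}f)\lesssim\sum_{z<3\ell}\|\nabla_zf\|^2 .
\end{equation}
For local $f$ we have $\la\Psi,f\ra=\la\Psi,\Pi f\ra=\mc D(\psi_{3\ell}-\psi_\ell,\Pi f)$. Since $\mc D(\psi_{3\ell}-\psi_\ell)=e_{3\ell}-e_\ell$,
\begin{equation}\label{eq:res}
\la\Psi,f\ra^2\lesssim(e_{3\ell}-e_\ell)\sum_{z<3\ell}\|\nabla_zf\|^2 .
\end{equation}
Take $f=\psi_N-\psi_\ell$, for which $\la\Psi,f\ra=\mc D(f)=e_N-e_\ell$, and let $N\to\infty$. We get $e_\infty-e_\ell\le C(e_{3\ell}-e_\ell)$, that is,
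\[
e_\infty-e_{3\ell}\le(1-1/C)(e_\infty-e_\ell).
\]
Hence $e_\infty-e_\ell\lesssim\ell^{-a_0}$ for some $a_0>0$. Finally take $f=\phi$ in \eqref{eq:res}.
\end{proof}

We let $\psi$ be the sum of $\psi_{\ell_0}$ and of its counterpart at the right end, and we fix $0<a<\min(a_0/100,1/2000)$.

\begin{lemma}\label{lem:source}
There is $\mf c>0$ such that, for large $n$ and finitely supported $f$,
\begin{equation}\label{eq:source}
n^2\la\mc L_nf,f\ra_\mu\le-2\mf c\,\mf D(f)+K\|f\|_\mu^2 .
\end{equation}
The same inequality holds with $(\nu,Cn)$ in place of $(\mu,K)$.
\end{lemma}

\begin{proof}
We have $2\la\mc L_nf,f\ra_\mu=-\sum_z\int r_z(\nabla_zf)^2d\mu+\la\mc L_n^*(1+\ep\psi),f^2\ra$. After multiplication by $n^2$, the first term is at most $-c\,\mf D(f)$. In the second,
\[
\mc L_n^*(1+\ep\psi)=\ep(\mc A^*1+\mc S\psi)+\ep^2\mc A^*\psi .
\]
The function $\mc A^*\psi$ is centered, depends on $2\ell_0$ sites at each end, and is $O(\ell_0^4)$. By \eqref{eq:poinc} it contributes $O(\ell_0^5\|f\|\mf D(f)^{1/2})$.

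Let $\Theta=\sum_{z<3\ell_0}(\nabla_z\phi)^2=O(\ell_0^{15})$. The left end contributes to the term of order $\ep$
\[
n^{3/2}\sum_{z<3\ell_0}\la\nabla_z\phi,\nabla_z(f^2)\ra\lesssim\big(n\la\Theta f,f\ra\big)^{1/2}\mf D(f)^{1/2}.
\]
Applying \eqref{eq:poinc} to $\Theta$ minus its mean gives
\[
n\la\Theta f,f\ra\lesssim n\ell_0^{-a_0}\|f\|^2+\ell_0^{16}\|f\|\,\mf D(f)^{1/2}.
\]
Young's inequality yields \eqref{eq:source}, since $n\ell_0^{-a_0}+\ell_0^{32}=o(K)$. For $\nu$, apply \eqref{eq:poinc} directly to $\mc A^*1$.
\end{proof}

\subsection{Feynman--Kac and Nash estimates}
In the next lemma $(\mu,K)$ is either of the two pairs of Lemma \ref{lem:source}, and $(\mc G_t)$ is any piecewise constant family of sets of heights contained in $\{\|h\|_\infty\le B\}$, with exit time $\mf t$. Let $f_t$ be the $\mu$-density of the law at time $t$ of the process killed at $\mf t$, and let $Y_t=\log^+\|f_t\|_\mu^2$. We write ``$V\le\gamma+\gamma'\mf D$ on $\mc G$'' if $\la Vf,f\ra_\mu\le\gamma\|f\|_\mu^2+\gamma'\mf D(f)$ for all $f$ supported in $\mc G$.

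\begin{lemma}\label{lem:FK}
\textup{(i)} Let $\beta>0$, $\gamma\ge0$, and suppose that $V_r\le\gamma+(\mf c/\beta)\mf D$ on $\mc G_r$ for $s\le r\le t$. Then, with overwhelming probability, either $\mf t\le t$ or
\[
\int_s^tV_r\,dr\le\gamma(t-s)+\beta^{-1}\big(Y_s+K(t-s)+\log^2n\big).
\]
\textup{(ii)} Let $1\le M\le n/4$ and $M^2t\ge\log^2n$. Suppose that, for $r\in[t/2,t]$, all heights in $\mc G_r$ satisfy $|h(x)-h(x')|\le\delta$ whenever $|x-x'|\le n/M$. Then
\[
Y_t\lesssim M\log n+M^2\delta^2+K/M^2 .
\]
In particular $Y_t\lesssim(1/t+\sqrt K)\log^2n$ for all $t\in[1/n,T+1]$.
\end{lemma}

\begin{proof}
(i) Weight the killed process by $\exp(\beta\int_s^rV)$. Its density $f$ solves $\partial_rf=\one_{\mc G_r}(n^2\mc L_n^{*,\mu}+\beta V_r)f$, and a change of $\mc G_r$ can only decrease its norm. By \eqref{eq:source}, $\log\|f\|_\mu$ grows at rate at most $K+\beta\gamma$. Since $\mu(\mc G_t)\lesssim\sqrt n$, the Cauchy--Schwarz inequality gives
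\[
\bb E\big[e^{\beta\int_s^tV}\one_{\mf t>t}\big]\lesssim n^{1/4}e^{Y_s+(K+\beta\gamma)(t-s)}.
\]
The claim follows from Markov's inequality.

(ii) Cut $\Lambda_n$ into $O(M)$ blocks with lengths between $n/2M$ and $n/M$. A \emph{cell} is a set of heights with prescribed values at all block endpoints. On a cell, $\nu$ is proportional to a product of uniform measures on blocks with fixed particle numbers. We use the logarithmic Sobolev inequality for the simple exclusion process \cite{Yau,LY}: on a block of length $\ell$, for any number of particles, $\mathrm{Ent}(f^2)\le C\ell^2\sum_zE[(\nabla_zf)^2]$, the sum being over the exchanges inside the block. This inequality tensorizes over the blocks.

Under $\nu_\rho$, an attainable value $\eta^\ell=m$ has probability at least $(\ell+1)^{-1}e^{-\ell m^2/\chi}$. Hence a cell which meets $\mc G_r$ has mass at least $\exp(-CM\log n-CM^2\delta^2)$. For $F=f_r^2/\|f_r\|^2$, the chain rule for the entropy gives
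\[
\int F\log F\,d\nu\lesssim\frac{\mf D(f_r)}{M^2\|f_r\|^2}+M\log n+M^2\delta^2 .
\]
By Jensen's inequality the left-hand side is at least $\log\|f_r\|^2-2\log\|f_r\|_{L^1(\nu)}$, and $\|f_r\|_{L^1(\nu)}\le2$. With \eqref{eq:source}, the function $Y=\log\|f_r\|_\mu^2$ therefore satisfies
\[
Y'\le-cM^2\big(Y-CM\log n-CM^2\delta^2\big)+2K\quad\text{on }[t/2,t].
\]
We also have $Y_{t/2}\le Y_0+Kt\lesssim n$, and the bound follows. For the last statement take $\delta=2B$ and $M=(t^{-1/2}+K^{1/4})\log n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dev}]
We first show that $Y_t\lesssim y_t\log^2n$ for $t\ge t_1$. For $t\le n^\kappa t_1$ this follows from the last statement of Lemma \ref{lem:FK}. For larger $t$ use (G2) and Lemma \ref{lem:FK}(ii) with $M=n/L_t=\sqrt{K/y_t}$. Indeed $M^2t\gtrsim n^\kappa$, $M\le y_t$, and $M^2\delta_t^2=K/M^2=y_t$. The same bound holds for $Y_{t-}$.

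By Young's inequality, $\pm V_r\le C(\mf r+\beta\mf b^2)+(\mf c/\beta)\mf D$ on $\mc G_r$ for all $\beta>0$. Lemma \ref{lem:FK}(i) and optimization over $\beta$ give the deviation estimate.

It remains to treat (G3). By Hoeffding's inequality, the random variable $X=\ell(\eta^\ell)^2\one\{\ell(\eta^\ell)^2>\log^2n\}$ satisfies $\int e^Xd\nu_\rho\le1+n^{-2}$. The sum in (G3) is an average, over the $\ell$ residue classes, of sums of independent copies of $X$. By Jensen's inequality its exponential moment is at most $2$.

Consider the heights with $\|h\|_\infty\le B$ which violate (G3) at time $t$, or are one move away from doing so. They form a set of measure at most $n^Ce^{-y_t\log^3n}$. By the Cauchy--Schwarz inequality and the bound on $Y_{t-}$, the killed process lies in this set at time $t-$ with probability $O(e^{-\log^3n})$. The total jump rate is $O(n^3)$ and $y_t$ changes $O(\log n)$ times, so the claim follows.
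\end{proof}

\section{Proof of the Boltzmann--Gibbs principle}\label{s6}

\subsection{Flows}
A function $W\in\mc V_{2R}$ has \emph{order} $p\in\{1,2,3\}$, with parameter $\theta\in(0,\frac12]$, if $\|W\|_\infty\lesssim1$ and $|\wt W(m)|\lesssim(|m-\rho|+\theta)^p$ on $[0,1]$. Write
\[
\eta^\ell_i=\tau_{(i-1)\ell}\eta^\ell,\qquad m_\ell=\max_{1\le i\le4R}|\eta^\ell_i|,\qquad\wt W(m)=\sum_dW_d\,(m-\rho)^d .
\]

\begin{lemma}\label{lem:flow}
Let $W$ have order $p$, and let $L$ be dyadic. Then
\[
W=W^L+\sum_{\ell\le L\ \mathrm{dyadic}}\ \sum_{1\le z<4R\ell}Q_{\ell,z}\,\big(\eta(z)-\eta(z+1)\big),\qquad W^L=\sum_dW_d\prod_{i=1}^d\eta_i^L .
\]
Here $Q_{\ell,z}$ is a function of $\eta$ which does not depend on $\eta(z),\eta(z+1)$, and
\[
|Q_{\ell,z}|\lesssim(m_\ell+\theta)^{p-1},\qquad|W^L|\lesssim(m_L+\theta)^p .
\]
\end{lemma}

\begin{proof}
Since $\wt W$ is a polynomial of bounded degree, $|W_d|\lesssim\theta^{(p-d)_+}$. This bounds $W^L$.

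Expand $W$ in monomials $\bar\eta(x_1)\cdots\bar\eta(x_d)$ with $x_1<\dots<x_d$. Move the $i$-th factor to the site $i$, successively for $i=1,\dots,d$. Each step produces terms $\eta(z)-\eta(z+1)$ multiplied by factors which avoid $z$ and $z+1$. These terms are admissible for $\ell=1$, because $m_1\ge\rho\wedge(1-\rho)$. The result is $W^1$.

To pass from $W^\ell$ to $W^{2\ell}$, replace $\eta_i^\ell$ by $\eta_i^{2\ell}$, successively for $i=d,\dots,1$. The difference $\eta_i^\ell-\eta_i^{2\ell}$ is a combination, with coefficients bounded by $1$, of the terms $\eta(z)-\eta(z+1)$ with $z,z+1\in((i-1)\ell,2i\ell]$. The other $d-1$ factors avoid this interval, and each is bounded by $m_\ell$.
\end{proof}

If $Q$ is unchanged by an exchange $z$, the change of variables associated with this exchange gives
\begin{equation}\label{eq:ibp}
|\la Q(\eta(z)-\eta(z+1))f,f\ra|\le\|Qf\|\,\|\nabla_zf\| .
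\end{equation}
The flow of $\tau_xW$ uses only exchanges $z>x$, and these do not change $H(x)$. We can therefore multiply it by any function of $H(x)$ and still apply \eqref{eq:ibp}.

\subsection{Proof of Proposition \ref{prop:BG}}
We use the decomposition \eqref{eq:decomp} in case I. It gives the pointwise bound at once. By the mirror symmetry it suffices to estimate the terms on the left half and in the middle. After a shift by $R$, the functions $W,g_D,W^0$ have orders $3,2,1$, with parameter $\ep$.

\emph{Bulk terms.} Consider first the terms with $x-R\ge\ell_0$. Apply Lemma \ref{lem:flow} with the largest dyadic $L\le L_r$. Since $L=o(n)$, the exchanges involved do not change $\psi$, so \eqref{eq:ibp} also holds under $\mu$.

On $\mc G_r$, condition (G2) gives $\ell\,\tau_xm_\ell\le\sqrt n\,\delta$ for $\ell\le L$. In particular $\tau_xm_L\lesssim\ep\sqrt y$. The remainders coming from $W$, $g_D$ and $W^0$ are thus at most a constant times
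\[
n\|\varphi\|_1(\ep\sqrt y)^3,\qquad\ep n\|\nabla_n\varphi\|_1(\ep\sqrt y)^2,\qquad\|\varphi\|_\infty\ep\sqrt y ,
\]
which are all bounded by the stated $\mf r$.

Let $Q_z$ be the total coefficient of $\eta(z)-\eta(z+1)$. By \eqref{eq:ibp} we may take $\mf b^2\lesssim n^{-2}\sup_{\mc G_r}\sum_zQ_z^2$. For a term of order $p$ with deterministic weights $u_x$, the Cauchy--Schwarz inequality gives
\[
\sum_zQ_z^2\preceq\max_{\ell\le L}\sum_xu_x^2\,\ell^2(\tau_xm_\ell+\ep)^{2p-2}.
\]
For $p=3$ the weights are given by $\varphi$, and
\[
\ell^2(m_\ell+\ep)^4\lesssim\log^4n+n\delta^2m_\ell^2\one\{\ell m_\ell^2>\log^2n\}.
\]
By (G3), the sum is $\preceq n\sigma^{-1/2}+n\delta^2y\sigma^{-1}$. For $p=2$ the weights are given by $\ep\nabla_n\varphi$, and $\ell^2(m_\ell+\ep)^2\lesssim n\delta^2$, so the sum is $\lesssim n\delta^2\sigma^{-3/2}$. For the single middle term, $Q_z\preceq\sigma^{-1/2}$ on $O(L)$ exchanges, so $\sum_zQ_z^2\preceq n\sigma^{-1}$. These bounds give the stated $\mf b$.

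\emph{Boundary terms.} The terms containing $\nabla_n\varphi$ with $x-R<\ell_0$ are $O(\ep\ell_0\sigma^{-1})$. What remains at the left end, multiplied by the density of $\mu$, is
\[
(1+\ep\psi)\Big[\sqrt n\,\varphi_0Z_{2R}\Gamma+\sum_{0\le x-R<\ell_0}\varphi_xZ_{x-R}\tau_xW+DA_-\varphi_0Z_0\Big].
\]
For $x\le2\ell_0$ we have $Z_x=Z_{2\ell_0}(1+O(\ep\ell_0))$. By \eqref{eq:Gamma}, the last display therefore equals
\[
\sqrt n\,\varphi_0Z_{2R}\big(\Gamma-\wt\Gamma(\rho)\big)+\varphi_0Z_{2\ell_0}\Psi+O(\ep\ell_0^4\sigma^{-1}),
\]
where
\[
\Psi=\Gamma_1-w\psi+DA_-+\sum_{0\le x-R<\ell_0}\big(\tau_xW-\wt W(\rho)\big).
\]
The definition of $A_-$ says exactly that $\Psi$ is centered. Also $\|\Psi\|_\infty\lesssim\ell_0^3$. By \eqref{eq:poinc}, the first two terms contribute $O(\sigma^{-1/2}(\ep+\ell_0^4/n))$ to $\mf b$. This proves the first part.

\emph{Quadratic variation.} Discard the $O(\ell_0)$ terms near the ends, and replace $Z_x$ by $Z_{x-R}$ on the left half, at a cost $O(\ep)$. The function $s_x-2\chi D$ has order $1$. Lemma \ref{lem:flow} gives $|Q_z|\lesssim L/n\le1$ and a remainder $O(\ep\sqrt y)=O(n^{-1/5})$.\qed

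\subsection{A one-sided estimate}
In the initial layer (G2) is not available, and we use a sign instead. In the next lemma, inequalities between functions and $\mf D$ are inequalities between quadratic forms in $L^2(\nu)$.

\begin{lemma}\label{lem:sign}
Let $W_x\in\mc V_{2R}$, $0\le x\le n/2$, have order $2$ and satisfy $\wt W_x(m)\le-c(m-\rho)^2+C\theta^2$, uniformly in $x$. Let $\omega_x\ge0$ be a function of $H(x)$ which is at most $P_*$ on a set $\mc G$. For dyadic $L\le n/(20R)$, we have on $\mc G$
\[
\sum_x\omega_x\tau_xW_x\le-c'\sum_x\omega_x(\tau_x\eta^L)^2+C\Big(\frac{\log^2n}L+\theta^2\Big)\sum_x\omega_x+CP_*\frac{L^2}{n^2}\,\mf D .
\]
\end{lemma}

\begin{proof}
Consider first one function $W$, and put $\mc E=\sum_{1\le z<8RL}\|\nabla_zf\|^2$. Let $X=\eta^\ell_i-\eta^\ell_{i+1}$, with $\ell\le L$ and $i\le4R$. It is a combination of $2\ell-1$ terms $\eta(z)-\eta(z+1)$ with coefficients at most $1$. It is unchanged by all the corresponding exchanges except $z=i\ell$, for which $X-(\eta(z)-\eta(z+1))/\ell$ is unchanged. Expanding one factor in $\la X^2f,f\ra$ and using \eqref{eq:ibp} gives
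\[
\|Xf\|^2\lesssim\big(\|Xf\|+\|f\|/\ell\big)\sqrt{\ell\mc E}+\|f\|^2/\ell .
\]
Hence $\|Xf\|\lesssim\ell^{-1/2}\|f\|+\sqrt{\ell\mc E}$. Since $\eta^\ell-\eta^{2\ell}=(\eta_1^\ell-\eta_2^\ell)/2$, summing over scales yields
\[
\|m_\ell f\|\lesssim\|\eta^Lf\|+\ell^{-1/2}\|f\|+\sqrt{L\mc E}.
\]
The flow terms of Lemma \ref{lem:flow} contribute at most $C\sum_\ell(\|m_\ell f\|+\theta\|f\|)\sqrt{\ell\mc E}$. Moreover $|W^L-\wt W(\rho+\eta^L)|\lesssim m_L\max_i|\eta_i^L-\eta^L|$. Altogether,
\[
\big|\big\la\big(W-\wt W(\rho+\eta^L)\big)f,f\big\ra\big|\lesssim\|\eta^Lf\|\,\Xi+\Xi^2,\qquad\Xi^2=\Big(\frac{\log^2n}L+\theta^2\Big)\|f\|^2+L\mc E .
\]
Now use the sign of $\wt W$ and Young's inequality. Apply the result, shifted by $x$, to $\sqrt{\omega_x}f$, and sum over $x$. Each exchange occurs for $O(L)$ values of $x$ and does not change the corresponding $\omega_x$.
\end{proof}

\section{The initial layer}\label{s7}

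We start with a local equilibrium estimate which is uniform in the initial configuration. Time is microscopic in its statement.

\begin{lemma}\label{lem:fritz}
Let $N=n^{1/4}$. Then $\sup_{\eta}\big|\bb E_\eta\frac1N\int_0^Nw(\eta_t)\,dt\big|\lesssim N^{-1/4}$.
\end{lemma}

\begin{proof}
Let $f$ be the density at time $t$ with respect to $\nu_\rho$. Put $f^j=E_jf$, $\mc H_j=\int f^j\log f^j\,d\nu_\rho\in[0,Cj]$, and $d_z=\|\nabla_z\sqrt{f^{z+4R}}\|^2$. For $j\le n/2$,
\[
\mc H_j'=\sum_{z\le j}\la fr_z,\nabla_z\log f^j\ra .
\]
We shall use that $f^{j'}\lesssim f^j$ when $0\le j'-j\le4R$. Write $r_z=(1-C\ep)s_z+\ep(b_z+Cs_z)$, with $C$ chosen so that the last bracket is non-negative. Since $\log u\le u$, this bracket contributes $O(\ep)$ for each $z$.

For the part $s_z$ with $z\le j-2R$, we may replace $f$ by $f^j$. By reversibility the term is at most $-c\|\nabla_z\sqrt{f^j}\|^2\le0$. By convexity it is at most $-cd_z$ if $z\le j-4R$.

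For $j-2R<z\le j$, replace $f$ by $F=f^{z+4R}$. The term equals $-\frac12\la s_z\nabla_zF,\nabla_z\log f^j\ra$. By reversibility it is at most a constant times
\[
\int\big(F(\eta)-F(\eta^z)\big)_+\log^+\frac{f^j(\eta^z)}{f^j(\eta)}\,d\nu_\rho\lesssim\int|\nabla_z\sqrt F|\sqrt{f^j(\eta^z)}\,d\nu_\rho\lesssim\sqrt{d_z},
\]
where we used $\log u\le\sqrt u$ and $F\lesssim f^j$.

Sum over $j$ with weights $e^{-j/\Lambda}$, where $\Lambda=\sqrt N$. The terms $z>n/4$ are negligible, since $d_z\lesssim1$. Young's inequality gives
\[
\frac d{dt}\sum_je^{-j/\Lambda}\mc H_j\le-c\Lambda\sum_{z\le n/4}e^{-z/\Lambda}d_z+C(1+\ep\Lambda^2).
\]
The weighted entropy is $O(\Lambda^2)$, so $\frac1N\int_0^N\sum_{z<2R}d_z\,dt\lesssim N^{-1/2}$. Finally, $|\la w,f\ra|\lesssim(\sum_{z<2R}d_z)^{1/2}$, by Lemma \ref{lem:poinc} applied to $\sqrt{f^{2R}}$ and convexity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:layer}]
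\emph{Step 1: a Lyapunov functional.} Fix a small $\delta>0$ and a Lipschitz function $\bar h$ with $\|h_0^n-\bar h\|_\infty\le\delta$ for large $n$. Let $k=\log^2n$. For $\vartheta=\pm k$ put
\[
\omega_x=\exp\big(\vartheta(h^n(x)-\bar h(\tfrac x{n-1}))-2k\delta\big),\qquad\mc N^\vartheta=\frac1n\sum_x\omega_x,\qquad P=\max_x\omega_x .
\]
In this proof $\mc G_t$ is the set where $\mc N^k<1$ and $\mc N^{-k}<1$, and $\mf t$ is its exit time. We use Lemma \ref{lem:FK} with the pair $(\nu,Cn)$.

On $\mc G_t$ we have $\|h^n-\bar h\|_\infty\le2\delta+1/\log n$. We also have $P\lesssim k\sqrt n$, since $\log\omega_x$ has increments $O(k\ep)$. It suffices to prove that $\bb P(\mf t\le t_1)\to0$. Since $\mc N^\vartheta_0\le e^{-k\delta}$, this follows from Dynkin's formula once we show that
\begin{equation}\label{eq:goal}
\limsup_n\bb E\int_0^{t_1\wedge\mf t}(\partial_t+n^2\mc L_n)\mc N^\vartheta\,dt\le0 .
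\end{equation}

Use Lemma \ref{lem:gen} in case II, with $\varphi_x=\exp(-\vartheta\bar h(\frac x{n-1})-2k\delta)$. We have $(\partial_t+n^2\mc L_n)\mc N^\vartheta=\vartheta\sqrt n\sum_x\varphi_xZ_xF_x$ and $|\nabla_n\varphi|\lesssim k\varphi$. Thus the drift is $\mc R+\mc R^{\mathrm{bnd}}$, where
\begin{align*}
\mc R&=k^2\sum_{0\le x<n_0-R}\omega_x\tau_xW_x+\text{mirror terms}+O(k^2P),\\
\mc R^{\mathrm{bnd}}&=-\vartheta\sqrt n\,\omega_{2R}\,w+\text{mirror term}.
\end{align*}
Up to a shift, $W_x=(1+O(k/n))W/\vartheta+O(\ep)g$, with deterministic coefficients. By \eqref{eq:WII} these functions satisfy the assumptions of Lemma \ref{lem:sign}, with parameter $k\ep$.

\emph{Step 2: a bound on $\mc R$.} Let $n^{0.45}\le\beta\le n^{1.001}$ and $\xi=1\wedge\sqrt{\beta/n}$. We claim that
\begin{equation}\label{eq:R}
\mc R\le-c\,\xi P^2+k^C\beta n^{-0.01}+\frac{\mf c}{2\beta}\mf D\qquad\text{on }\mc G_t .
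\end{equation}
Split $\omega=\omega'+\omega''$, with $\omega'_x=(1-\xi)\omega_x\one\{\omega_x\le n^{0.41}\}$. Apply Lemma \ref{lem:sign} to $\omega'$ with a dyadic scale $L'\simeq n^{1.01}/\beta$, and to $\omega''$ with a dyadic scale $L''\simeq n^{0.7}/\sqrt\beta$.

The total coefficient of $\mf D$ is at most
\[
k^Cn^{-2}\big(n^{0.41}L'^2+\sqrt n\,L''^2\big)\lesssim k^Cn^{-0.02}/\beta .
\]
We have $\sum_x\omega_x'\le n$ and $\sum_x\omega_x''\le n(\xi+n^{-0.82}P^2)$. Since $n/L''\simeq n^{0.8}\sqrt{\beta/n}\le n^{0.801}\xi$, the other positive terms from the lemma are at most
\[
k^C\big(\beta n^{-0.01}+n^{-0.019}\xi P^2\big).
\]
As $\omega''\ge\xi\omega$, the negative terms are at most $-c'\xi k^2X$. Here $X$ is the sum of $\sum_{x<n_0-R}\omega_x(\tau_x\eta^{L''})^2$ and of its mirror image.

We now compare $X$ with $P$. Write $L=L''$. Since $L\lesssim n^{0.475}$, the weights $\omega_x$ are comparable over distances $O(L)$, and
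\[
|\omega_{x+L}-\omega_x|\lesssim kL\,\omega_x\big(\ep|\tau_x\eta^L|+1/n\big).
\]
Consider the averages of $\omega$ over consecutive blocks of length $L$ in the left half. The smallest is $O(1)$. Their total variation is at most
\[
\frac1L\sum_x|\omega_{x+L}-\omega_x|\lesssim k(\sqrt X+1),
\]
by the Cauchy--Schwarz inequality and $\sum_x\omega_x\le n$. The same holds on the right half. Hence $k^2X\ge cP^2-Ck^2$. Finally, the term $O(k^2P)$ is at most a small multiple of $\xi P^2$ plus $Ck^4/\xi$, and $1/\xi\le n^{0.275}$. This proves \eqref{eq:R}.

By \eqref{eq:poinc},
\[
\mc R^{\mathrm{bnd}}\le Ck^2\frac\beta nP^2+\frac{\mf c}{2\beta}\mf D .
\]
When $\beta\le n^{0.99}$, the first term is absorbed by $-c\,\xi P^2$.

\emph{Step 3: integration in time.} Cover $[0,t_1]$ by $[0,1/n]$ and the intervals $[2^j/n,2^{j+1}/n]$. On an interval $[s,s+\sigma]$ of this family take $\beta=n^{0.001}/\sigma$, which lies in the range of Step 2. Let $t_0\simeq n^{-0.98}$ be one of the endpoints.

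Apply Lemma \ref{lem:FK}(i) to $\mc R$ before time $t_0$, and to $\mc R+\mc R^{\mathrm{bnd}}$ afterwards. These functions are polynomially bounded before $\mf t$. A union bound over a fine grid of final times therefore lets us stop the integrals at $\mf t$ and take expectations. By Lemma \ref{lem:FK}(ii), and $Y_0\lesssim n$ for the first interval, each interval contributes at most
\[
k^Cn^{-0.009}+Cn^{-0.001}\big(1+\sqrt n\,\sigma+n\sigma^2\big)\log^2n\preceq n^{-0.009}+n^{a-0.001}.
\]
There are $O(\log n)$ intervals, so the total vanishes.

\emph{Step 4: the boundary term before $t_0$.} Divide $[0,t_0]$ into intervals of length $N/n^2$, with $N=n^{1/4}$, and freeze $\omega_{2R}$ at the beginning of each one. Before $\mf t$ we have $k\sqrt n\,\omega_{2R}\lesssim k^2n$. During one interval, the variation of $\log\omega_{2R}$ has expectation $O(k\ep N)$. The interval containing $\mf t$ contributes $O(k^2N/n)$. The Markov property and Lemma \ref{lem:fritz} give
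\[
\Big|\bb E\int_0^{t_0\wedge\mf t}\mc R^{\mathrm{bnd}}dt\Big|\lesssim k^2nt_0\big(N^{-1/4}+k\ep N\big)+k^2N/n\longrightarrow0 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Computations involving the generator}\label{app}

We treat two cases together:
\[
\text{case I: }(\vartheta,d)=(\lambda,D);\qquad\text{case II: }(\vartheta,d)=(\pm k,0),\quad k=\log^2n .
\]
Let $\theta=\vartheta\ep$, $e(s)=(e^{\theta s}-1)/\theta$, $Z_x=e^{\vartheta h^n(x)}$, $g_d=g-d\bar\eta(0)$, $n_0=\lfloor n/2\rfloor$, and
\[
F_x=r_xe(\iota_x)+\ep^3v_n-d\big[e(\bar\eta(x+1))+e(-\bar\eta(x))\big].
\]
For $\theta=0$ the formulas are understood as limits.

Multiply the first identity in (H2) by $\sum_zz\bar\eta(z)$, summed over a large interval, and integrate against $\nu_m$. This gives
\begin{equation}\label{eq:gprime}
\wt g\,'(m)=\wt c(m)\ge\min c>0 .
\end{equation}
In particular $|\wt g_D(m)|\lesssim(m-\rho)^2$.

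\begin{lemma}\label{lem:gen}
There are functions $W,W^0$ of the sites in $(-R,R]$, bounded by $C(1+|\vartheta|)$, and a function $\Gamma\in\mc V_{2R}$, such that
\begin{align}
\sqrt n\sum_x\varphi_xZ_xF_x={}&\sum_{R\le x<n_0}Z_{x-R}\,\tau_x\big(\varphi_xW-\ep\nabla_n\varphi_x\,g_d\big)\label{eq:decomp}\\
&+\sqrt n\,\varphi_0Z_{2R}\Gamma+O\Big(\ep Z_0\max_{1\le x\le R}|\nabla_n\varphi_x|\Big)\notag\\
&+\text{mirror terms}+Z_{n_0-R}\,\tau_{n_0}\big(\varphi_{n_0}W^0-\ep\nabla_n\varphi_{n_0}\,g_d\big),\notag
\end{align}
and $\Gamma=-w+O(\ep+|\theta|)$. Let $\varrho=|m-\rho|+\ep+|\theta|$. In case I, $|\wt W(m)|\lesssim\varrho^3$, $|\wt{W^0}(m)|\lesssim\varrho$, and
\begin{equation}\label{eq:Gamma}
\wt\Gamma(\rho)=\ep\Gamma_1+O(\ep^2),\qquad\Gamma_1=\sum_{x<R}\Big[\int\iota_xb_x\,d\nu_\rho+J(\rho)\Big]+\frac{D\lambda\chi}2 .
\end{equation}
In case II,
\begin{equation}\label{eq:WII}
|\wt W(m)/\vartheta|\lesssim\varrho^2,\qquad\wt W(m)/\vartheta\le-c(m-\rho)^2+C\theta^2 .
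\end{equation}
\end{lemma}

\begin{proof}
\emph{The decomposition.} In the bulk, (H2) gives $F_x=\tau_{x+1}g_d-\tau_xg_d+O(\ep+|\theta|)$. Define $W$ by
\begin{equation}\label{eq:W}
Z_xF_x=Z_{x+1-R}\,\tau_{x+1}g_d-Z_{x-R}\,\tau_xg_d+\ep Z_{x-R}\,\tau_xW .
\end{equation}
For $x\ge n_0$ use the mirror identity, whose gradient part is $Z_{x+R}\tau_{x+1}g_d-Z_{x+R-1}\tau_xg_d$. A summation by parts gives \eqref{eq:decomp} with
\[
\Gamma=\frac1{Z_{2R}}\Big(\sum_{x<R}Z_xF_x-Z_0\tau_Rg_d\Big),\qquad W^0=\sqrt n\Big(1-e^{\theta\sum_{|z|<R}\bar\eta(z)}\Big)g_d .
\]
To leading order $\Gamma=-w$. In case I, $\wt{W^0}(\rho)=-\lambda\chi\wt g_D'(\rho)+O(\ep)=O(\ep)$, which gives the bound on $\wt{W^0}$.

\emph{An exact formula.} Let $\mf m(\gamma)=e^\gamma/(1+e^\gamma)$. Let $\Lambda(\gamma',\gamma)$ be the mean of $r_0(e^{(\gamma'-\gamma)\iota_0}-1)$, for the bulk rate $r_0$ on $\bb Z$, under the product measure with density $\mf m(\gamma')$ on the sites $z\le0$ and $\mf m(\gamma)$ on the sites $z\ge1$.

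By (H2), $\nu_{\mf m(\gamma_0)}$ is invariant for the bulk dynamics on $\bb Z$. Test this invariance on the function
\[
\exp\Big((\gamma_1-\gamma_0)\sum_{0<z\le2R}\eta(z)+(\gamma_2-\gamma_0)\sum_{2R<z\le4R}\eta(z)\Big).
\]
Only three exchanges contribute, and we obtain
\[
\Lambda(\gamma_0,\gamma_1)+\Lambda(\gamma_1,\gamma_2)+\Lambda(\gamma_2,\gamma_0)=0 .
\]
Thus $\Lambda(\gamma',\gamma)$ is the increment of a function of one variable. Differentiating on the diagonal identifies it:
\[
\Lambda(\gamma',\gamma)=-\ep\int_\gamma^{\gamma'}J(\mf m(s))\,ds .
\]
Let $m=\mf m(\gamma)$, and let $\bar m$ and $\bar J$ be the averages of $\mf m$ and $J\circ\mf m$ between $\gamma$ and $\gamma+\theta$. Then $G:=\int e^{\theta\bar\eta(0)}d\nu_m=e^{\theta(\bar m-\rho)}$. The factor $Z_x/Z_{x-R}$ tilts the sites in $(x-R,x]$ from $\gamma$ to $\gamma+\theta$. Dividing \eqref{eq:W} by $Z_{x-R}$ and integrating, we get
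\[
\ep\wt W(m)=G^R\Big(\ep^3v_n-\ep\bar J-d\,\frac{G+G^{-1}-2}\theta\Big)-(G-1)\wt g_d(m).
\]
By (H3) and Taylor's formula,
\[
\bar J=J(\rho)-\lambda D\Big((\bar m-\rho)^2+\frac{\theta^2\chi^2}{12}\Big)+O(\varrho^3).
\]
In case I, the choice of $v_n$ gives $\ep^3v_n-\ep\bar J=D\theta(\bar m-\rho)^2+O(\ep\varrho^3)$. This cancels the term containing $d$, up to $O(\ep\varrho^3)$. The last term is also $O(\ep\varrho^3)$, so $|\wt W|\lesssim\varrho^3$. In case II,
\[
\wt W(m)/\vartheta=-(m-\rho)\wt g(m)+O\big(|\theta|\,|m-\rho|+\varrho^2/k\big),
\]
and \eqref{eq:WII} follows from \eqref{eq:gprime}.

\emph{The boundary constant.} In case I we compute the mean of $\Gamma$ under $\nu_\rho$ term by term. The function $s_xe(\iota_x)Z_x/Z_{2R}=\theta^{-1}s_x\nabla_x(Z_x/Z_{2R})$ is centered, by reversibility. The terms containing $b_x$ and $v_n$ give the sum in \eqref{eq:Gamma}. The terms containing $D$ telescope to $De(-\bar\eta(R))Z_R/Z_{2R}$, whose mean is $D\theta\chi/2+O(\ep^2)$. Finally, the mean of $-\tau_Rg_D\,Z_0/Z_{2R}$ is $\theta\chi\wt g_D'(\rho)+O(\ep^2)=O(\ep^2)$.
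\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).

\bibitem{CS} I. Corwin and H. Shen, Open ASEP in the weakly asymmetric regime, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{DT} A. Dembo and L.-C. Tsai, Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang equation, \emph{Comm. Math. Phys.} 341 (2016).

\bibitem{Fa} M. Fathi, A two-scale approach to the hydrodynamic limit, part II: local Gibbs behavior, arXiv:1210.7431.

\bibitem{Fr} J. Fritz, On the diffusive nature of entropy flow in infinite systems, \emph{Comm. Math. Phys.} 133 (1990).

\bibitem{GGM} A. Giunti, C. Gu and J.-C. Mourrat, Quantitative homogenization of interacting particle systems, \emph{Ann. Probab.} 50 (2022).

\bibitem{GJ} P. Gon\c calves and M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).

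\bibitem{GJS} P. Gon\c calves, M. Jara and S. Sethuraman, A stochastic Burgers equation from a class of microscopic interactions, \emph{Ann. Probab.} 43 (2015).

\bibitem{GPS} P. Gon\c calves, N. Perkowski and M. Simon, Derivation of the stochastic Burgers equation with Dirichlet boundary conditions from the WASEP, \emph{Ann. H. Lebesgue} 3 (2020); arXiv:1710.11011.

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. Westdickenberg, A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 45 (2009).

\bibitem{GP} M. Gubinelli and N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{JM} M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

\bibitem{LS} C. Landim and S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.

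\bibitem{LY} T.-Y. Lee and H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, \emph{Ann. Probab.} 26 (1998).

\bibitem{Par} S. Parekh, The KPZ limit of ASEP with boundary, \emph{Comm. Math. Phys.} 365 (2019).

\bibitem{Y22} K. Yang, KPZ equation from non-simple variations on open ASEP, \emph{Probab. Theory Related Fields} 183 (2022).

\bibitem{Y23} K. Yang, Fluctuations for some non-stationary interacting particle systems via Boltzmann--Gibbs principle, arXiv:2204.08456.

\bibitem{Y24} K. Yang, KPZ equation from ASEP plus general speed-change drift, arXiv:2409.10513.

\bibitem{Ygl} K. Yang, KPZ equation from a class of nonlinear SPDEs in infinite volume, arXiv:2507.10545.

\bibitem{Y25} K. Yang, KPZ equation from open ASEP with general boundary asymmetry, arXiv:2507.11537.

\bibitem{Y26} K. Yang, Half-space KPZ equation from a class of nonlinear SPDEs, arXiv:2609.40352.

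\bibitem{Yau} H.-T. Yau, Logarithmic Sobolev inequality for generalized simple exclusion processes, \emph{Probab. Theory Related Fields} 109 (1997).

\end{thebibliography}

\end{document}
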